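# The motivic Tamagawa number of a simply connected group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behrend and Dhillon conjectured a formula for the class of the stack of $G$-bundles on a curve in the completed Grothendieck ring of varieties modulo $G$-torsor relations. It is the motivic form of Weil's conjecture that the Tamagawa number is one. We prove it for every split simply connected group without a factor $E_8$, on every curve with a rational point, when the characteristic is not a torsion prime of $G$. For all split simply connected groups and all fields, we prove the formula for the locus of generically trivial bundles, with no relations imposed. In characteristic zero we obtain the full formula in the completed Grothendieck ring of Chow motives, including type $E_8$.

## 1. Introduction

Let $\widehat{\mathcal M}$ be the dimensional completion of $K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$. For $k$ algebraically closed of characteristic zero, Gordon [Go] constructed an $\widehat{\mathcal M}$-valued Haar measure on $G(k((t)))$ that gives $G(k[[t]])$ the volume $[G]$. The central global statement about classical Haar measures on such groups is Weil's conjecture on Tamagawa numbers. Behrend and Dhillon [BD] formulated its motivic version.

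Throughout, $k$ is a field and $C$ is a smooth projective geometrically connected curve of genus $g$ with a point $x\in C(k)$. The group $G$ is split, semisimple and simply connected, with fundamental degrees $d_1,\dots,d_r$. Put $Z(C,z)=\sum_n[C^{(n)}]z^n$ and

$$\mathsf V=\mathbb L^{(g-1)\dim G}\prod_{i=1}^r Z(C,\mathbb L^{-d_i})\in\widehat{\mathcal M}^\times .$$

Since $\mathbb L^{-\dim G}[G]=\prod(1-\mathbb L^{-d_i})$, the element $\mathsf V^{-1}$ is the analogue of the Tamagawa volume of the integral adelic points of $G$.

Let $\widehat{\mathcal M}^G$ be the quotient of $\widehat{\mathcal M}$ by the closed ideal generated by the *torsor relations* $[Y]-[X\times G]$, where $Y\to X$ is a $G$-torsor. (Taking the closure is implicit in [BD, §2.3], where the relations are applied to infinite sums.)

**Conjecture** [BD, §3]. $[\mathrm{Bun}_G]=\mathsf V$ in $\widehat{\mathcal M}^G$.

### Previous results

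Behrend and Dhillon proved the conjecture for $G=\mathrm{SL}_n$ and for $C=\mathbb P^1$. Its Hodge realization follows from Atiyah–Bott [AB] and Teleman [Te]; see [LS] for recent work on Hodge numbers. Its point-counting realization is Harder's theorem [Ha], which Gaitsgory and Lurie extended to nonconstant groups [GL]. For vector bundles, there is a motivic version of Harder's theorem on Eisenstein series [FSS] and a formula for the Voevodsky motive [HP]. I know of no earlier proof in arbitrary genus for a simple group outside type $A$, even in the Grothendieck ring of Chow motives.

### New results

The torsion primes of $G$ are those of its simple factors:

| Type | Torsion primes |
|---|---|
| $A_n$, $C_n$ | none |
| $B_n\ (n\ge3)$, $D_n\ (n\ge4)$, $G_2$ | 2 |
| $F_4$, $E_6$, $E_7$ | 2, 3 |
| $E_8$ | 2, 3, 5 |

**Theorem A.** *Suppose that $G$ has no factor $E_8$ and that $\operatorname{char}k$ is not a torsion prime of $G$. Then $[\mathrm{Bun}_G]=\mathsf V$ in $\widehat{\mathcal M}^G$.*

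For $\mathrm{Sp}_{2n}$ the torsor relations are vacuous, so the formula holds in $\widehat{\mathcal M}$ over every field.

A bundle on $C_K$ is *generically trivial* if it is trivial over $K(C)$. These are the bundles classified by the adelic double quotient of $G$. A family $f:\mathcal S\to\mathrm{Bun}_G$ is generically trivial if all its field-valued points are. Motivic measures on stacks are defined in §2.

**Theorem B.** *For every $G$ and $k$, there is a motivic measure $m$ on $\mathrm{Bun}_G$ of total mass $1$ such that $f^*m=\mathsf V^{-1}[\mathcal S]$ for every generically trivial family $f:\mathcal S\to \mathrm{Bun}_G$ of finite type. It is a limit of normalized classes of generically trivial families.*

Thus $\mathsf Vm$ serves as the characteristic function of the generically trivial locus, and this locus has volume $\mathsf V$ in $\widehat{\mathcal M}$ itself.

The *Severi–Brauer relations* are the elements $[R_{X'/X}Y]-[R_{X'/X}\mathbb P^n]$. Here $X'\to X$ is finite étale, $R_{X'/X}$ is Weil restriction, and $Y\to X'$ is a Severi–Brauer scheme of relative dimension $n$.

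**Theorem C.** *Let $\operatorname{char}k=0$. For every $G$, including $E_8$, we have $[\mathrm{Bun}_G]=\mathsf V$ modulo the closed ideal generated by the Severi–Brauer relations. In particular, this equality holds in the dimensionally completed Grothendieck ring of Chow motives with rational coefficients.*

I do not prove the conjecture for $E_8$ with only the $E_8$-torsor relations. Nor do I treat the extension to groups that are not simply connected, which is also proposed in [BD].

### Method

Sections 3–5 prove Theorem B by showing that horocycles equidistribute. This is a form of the method of Langlands [La] and Harder, whose use here was suggested in [BD].

A second difficulty has no counterpart over finite fields. Over the residue fields of $\mathrm{Bun}_G$, bundles need not be generically trivial. Sections 6 and 7 show that, modulo the torsor relations, every field may be treated as if it had cohomological dimension at most one at the torsion primes. The proof alternates two steps. A counting argument, in the spirit of Wedderburn's theorem on finite division rings, lowers the cohomological degree. The Bass–Tate argument raises the degree of the field extension. Known cases of Serre's Conjecture II then give generic triviality.

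## 2. Motivic measures on stacks

Varieties are separated schemes of finite type. Stacks are algebraic and locally of finite type over $k$, with affine diagonal. We use the standard formalism of [Ek, FSS].

For a stack $\mathcal X$, take the $\mathbb Z[\mathbb L^{\pm1}]$-module generated by classes $[\mathcal Y\to\mathcal X]$ with $\mathcal Y$ of finite type. Impose the scissor relations, and the relation $[\mathcal Y']=\mathbb L^n[\mathcal Y]$ for vector bundles $\mathcal Y'\to\mathcal Y$ of rank $n$. Let $\mathrm{Fil}_d$ be spanned by the elements $\mathbb L^{-n}[\mathcal Y]$ with $\dim\mathcal Y-n\le d$. The completion $M(\mathcal X)$ is the module of *motivic measures*, and $M(\operatorname{Spec}k)=\widehat{\mathcal M}$.

We use the following facts.

- Pushforward $f_!$ preserves the filtration. Pushforward to the point is written $\int$. Pullback along a finite type morphism with fibres of dimension at most $e$ sends $\mathrm{Fil}_d$ to $\mathrm{Fil}_{d+e}$. Base change holds.
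- A finite type stack is stratified by quotients $[S/\mathrm{GL}_n]$ [Kr], and $[\mathrm{GL}_n]$ is a unit. Identities on such a stack can therefore be checked after pullback to varieties.
- A representable morphism of finite type stacks that is an equivalence on $K$-points for all fields $K$ identifies their classes. This follows by noetherian induction.
- For $\phi\in M(\mathcal X)$, we have $\int_{\mathcal U}\phi\to\int\phi$ as $\mathcal U$ exhausts $\mathcal X$ through finite type open substacks.

Write $\mathcal B=\mathrm{Bun}_G$. Its class converges in $M(\mathcal B)$, because the dimensions of the Harder–Narasimhan strata tend to $-\infty$ [BD, §3].

Fix a Borel subgroup $B=TN$. Let $W$ be the Weyl group, $\ell$ its length function, $\rho$ half the sum of the positive roots, and $u=\dim N$. Put $C^\circ=C\setminus\{x\}$. Constants $O(1)$ depend only on $G$ and $g$.

## 3. Convergence of horocycles

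For $\lambda\in X_*(T)$, let $\mathcal T_\lambda$ be the $T$-bundle with $\chi(\mathcal T_\lambda)=\mathcal O(-\langle\chi,\lambda\rangle x)$ for every character $\chi$. Let $\mathcal N_\lambda$ classify $B$-bundles $P_B$ with an identification of the induced $T$-bundle with $\mathcal T_\lambda$. Filtering $N$ by root groups exhibits $\mathcal N_\lambda$ as a tower of torsors under vector bundle stacks. By Riemann–Roch,

$$[\mathcal N_\lambda]=\mathbb L^{n(\lambda)},\qquad n(\lambda)=\langle2\rho,\lambda\rangle+u(g-1).$$

Let $\widetilde{\mathcal B}$ classify pairs $(P,b)$ with $P\in\mathcal B$ and $b\in P_x/B$. For $w\in W$, let $\mathcal N_{\lambda,w}$ classify pairs $(P_B,b)$ with $P_B\in\mathcal N_\lambda$ and $b\in P_{B,x}\times^B(BwB/B)$. The measure

$$m_{\lambda,w}=\mathbb L^{-n(\lambda)-\ell(w)}[\mathcal N_{\lambda,w}\to\widetilde{\mathcal B}]$$

has total mass $1$. The *depth* of $\lambda$ is the minimum of $\langle\alpha,\lambda\rangle$ over the simple roots $\alpha$. We write $\lambda\to\infty$ when the depth tends to infinity.

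**Proposition 3.1.** *As $\lambda\to\infty$, the measures $m_{\lambda,w}$ converge in $M(\widetilde{\mathcal B})$ to a limit $\widetilde m$ that is independent of $w$.*

We first treat rank two. For $d\ge0$, let $\mathcal V_d$ classify rank two bundles $\mathcal E$ with an isomorphism $\det\mathcal E\cong\mathcal O(dx)$ and a line $l\subset\mathcal E_x$. Let $\mathcal S^0_d\to\mathcal V_d$ classify nowhere vanishing sections $v$ with $v(x)\in l$. Let $\mathcal S_d^1$ classify those with $v(x)\notin l$.

**Lemma 3.2.** *Put $c_2=(\mathbb L-1)\mathbb L^{-2g}Z(C^\circ,\mathbb L^{-2})^{-1}$. For $\epsilon=0,1$,*

$$\mathbb L^{-d-\epsilon}[\mathcal S_d^\epsilon]-c_2[\mathcal V_d]\in\mathrm{Fil}_{-d/8+O(1)}M(\mathcal V_d).$$

*Proof.* Let $d/2+e$ be the largest degree of a line subbundle of $\mathcal E$ over an algebraic closure. Counting extensions shows that the stratum with a given $e>0$ has dimension at most $-2e+O(1)$. On this stratum $h^0(\mathcal E)\le d+e+2$. The strata with $e>d/8$ therefore contribute only to the error term, and we restrict to the open locus $e\le d/8$.

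For $j\ge0$, let $\mathcal X_j$ classify, over this locus:

- nonzero effective divisors $D_1,\dots,D_j$ on $C^\circ$, with sum $D$;
- a section $v\in H^0(\mathcal E(-D))$ with $v(x)\neq0$, in the position prescribed by $\epsilon$.

Split $\mathcal X_j$ into the part $\mathcal X'_j$ where the zero divisor of $v$ equals $D$, and its complement. Appending the residual divisor identifies the class of the complement with $[\mathcal X'_{j+1}]$. Hence $[\mathcal S_d^\epsilon]=[\mathcal X_0']=\sum_j(-1)^j[\mathcal X_j]$, a finite sum.

Let $n=\deg D$. Every line bundle quotient of $\mathcal E$ has degree at least $3d/8$. If $n<3d/8-2g+1$, Serre duality gives $H^1(\mathcal E(-D-x))=0$. The choices of $v$ then have class $(\mathbb L-1)\mathbb L^{d+\epsilon-2n-2g}$.

For larger $n$, nonzero sections exist only if $n\le5d/8$, and then $h^0(\mathcal E(-D))\le2(5d/8-n+1)$. The choices of divisors and section have dimension at most $5d/4-n+2\le7d/8+O(1)$.

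Within the stated error, we may therefore use the formula for small $n$ for all $n$. The resulting coefficient is

$$(\mathbb L-1)\mathbb L^{-2g}\sum_j(-1)^j\bigl(Z(C^\circ,\mathbb L^{-2})-1\bigr)^j=c_2.\qquad\square$$

*Proof of Proposition 3.1.* Fix a simple root $\alpha$, with reflection $s$, fundamental weight $\omega$ and minimal parabolic $Q\supset B$. Since $G$ is simply connected, the Levi quotient of $Q$ has a two-dimensional representation $V_\alpha$ with weights $\omega$ and $\omega-\alpha$. Together with the map to $Q^{\mathrm{ab}}=T/\alpha^\vee(\mathbb G_m)$, it identifies the Levi quotient with

$$\{(h,t)\in\mathrm{GL}_2\times Q^{\mathrm{ab}}:\det h=(2\omega-\alpha)(t)\}.$$

Suppose $\ell(sw)>\ell(w)$. Then $Q\cap wBw^{-1}\subset B$. So there is a $Q$-equivariant map $QwB/B\to Q/B=\mathbb P(V_\alpha)$. Its fibre over the base point is $BwB/B$, and the complement of that fibre is $BswB/B$.

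Let $\mathcal Q$ classify $Q$-bundles $P_Q$ whose $Q^{\mathrm{ab}}$-bundle is identified with the one induced from $\mathcal T_\lambda$, together with a point of $P_{Q,x}\times^Q(QwB/B)$. Put $d=\langle\alpha,\lambda\rangle$. The bundle $V_\alpha(P_Q)\otimes\omega(\mathcal T_\lambda)^{-1}$, with the line determined by that point, defines a morphism $\varphi:\mathcal Q\to\mathcal V_d$. It is smooth and of finite type, of relative dimension

$$n'=\ell(w)+\sum_{\beta>0,\ \beta\neq\alpha}(\langle\beta,\lambda\rangle+g-1).$$

Reductions of $P_Q$ to $B$ are line subbundles of $V_\alpha(P_Q)$. Thus $\varphi^*\mathcal S_d^0=\mathcal N_{\lambda,w}$ and $\varphi^*\mathcal S_d^1=\mathcal N_{\lambda,sw}$. Lemma 3.2 gives

$$m_{\lambda,w}\equiv c_2\,\mathbb L^{1-g-n'}[\mathcal Q\to\widetilde{\mathcal B}]\equiv m_{\lambda,sw}\pmod{\mathrm{Fil}_{-d/8+O(1)}}.$$

The middle term is unchanged by $\lambda\mapsto\lambda+\alpha^\vee$.

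The simple coroots form a basis of $X_*(T)$. Two cocharacters of depth at least $R$ can be joined by steps $\pm\alpha^\vee$ that stay within a bounded distance of the segment between them. Along this path the depth is at least $R-O(1)$. Since each $\mathrm{Fil}_d$ is a subgroup, the errors do not accumulate. So all $m_{\lambda,w}$ of depth at least $R$ agree modulo $\mathrm{Fil}_{-R/8+O(1)}$. $\square$

Let $m$ be the pushforward of $\widetilde m$ to $\mathcal B$. Then

$$m=\lim_{\lambda\to\infty}\mathbb L^{-n(\lambda)}[\mathcal N_\lambda\to\mathcal B],\qquad\int m=1.$$

## 4. Invariance of the limit

**Proposition 4.1.** *There is $c\in\widehat{\mathcal M}$ such that $f^*m=c[\mathcal S]$ for every generically trivial family $f:\mathcal S\to\mathcal B$ of finite type.*

*Proof.* Let $t$ be a local parameter at $x$. Let $I$ be the standard Iwahori subgroup of the loop group. For a simple affine reflection $s$, let $\mathbf P_s=I\cup IsI$. For an affine variety $S$ and $h\in G(\mathcal O(S)[t^{\pm1}])$, glue the trivial bundles on $C^\circ$ and near $x$ by $h$, and take the standard flag in the local trivialization. This defines $f_h:S\to\widetilde{\mathcal B}$.

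*Step 1: $f_h^*\widetilde m=f_{hp}^*\widetilde m$ for every $p\in G(\mathcal O(S)[t^{\pm1}])$ lying in $\mathbf P_s$.*

The bundle $\mathcal T_\lambda$ is canonically trivial on $C^\circ$, and $B$-reductions extend uniquely across $x$. So the points of $f_h^*\mathcal N_{\lambda,w}$ over a $K$-point of $S$ are the maps $\gamma:C^\circ_K\to G/N$ with

$$h^{-1}\gamma\in I\,w^{-1}t^{-\lambda}N(K((t))).$$

For $y$ in the affine Weyl group, the Iwasawa decomposition gives

$$\mathbf P_s\,y\,N(K((t)))=I\,y\,N(K((t)))\ \sqcup\ I\,sy\,N(K((t))).$$

Write $s=vt^{-\nu}$, where $v\in W$ is a reflection and $\nu\in X_*(T)$, and take $y=t^{-\lambda}$. The pullbacks of $\mathcal N_{\lambda,1}\sqcup\mathcal N_{\lambda+\nu,v}$ by $f_h$ and by $f_{hp}$ then parametrize the same maps $\gamma$ over every field. The locus in their fibre product over $S$ where the two maps agree projects bijectively to each of them on field-valued points. So they have the same class over $S$.

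Divide by $\mathbb L^{n(\lambda)}$ and let $\lambda\to\infty$. Proposition 3.1 gives

$$(1+\mathbb L^j)(f_h^*\widetilde m-f_{hp}^*\widetilde m)=0,\qquad j=\langle2\rho,\nu\rangle+\ell(v).$$

The integer $j$ is odd, hence nonzero, so $1+\mathbb L^j$ is a unit.

*Step 2: a generically trivial bundle $P$ on $C_K$ is trivial on $C_K^\circ$ and near $x$.*

This is the argument of [DS]. The bundle has a $B$-reduction, so it is Zariski locally trivial. On the affine curve $C_K^\circ$, every rank two bundle has a nowhere vanishing section. Applying this to $V_\alpha$ changes the reduction so that the line bundle attached to the corresponding fundamental weight becomes trivial. Those attached to the other fundamental weights are unchanged. After doing this for each $\alpha$ we have an $N$-reduction, and $N$-bundles on affine schemes are trivial.

*Step 3.* Let $f:S\to\widetilde{\mathcal B}$ be a generically trivial family, with $S$ an integral variety and $K=k(S)$. By Step 2, its generic point is obtained by gluing from a coset in $G(K((t)))/I$. Since $G$ is simply connected, the affine Bruhat decomposition gives a representative $h=p_1\cdots p_n$ with $p_i\in\mathbf P_{s_i}\cap G(K[t^{\pm1}])$.

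The $p_i$ and the isomorphism $f\cong f_h$ spread out to a dense open subset of $S$. There, Step 1 gives $f^*\widetilde m=\widetilde c\,[S]$, where $\widetilde c\in\widehat{\mathcal M}$ is the pullback of $\widetilde m$ to the trivial flagged bundle over $k$. Noetherian induction gives this identity on all of $S$, and §2 extends it to stacks.

Finally, $\widetilde{\mathcal B}\to\mathcal B$ pulls back to a piecewise trivial $G/B$-bundle on any generically trivial family over a variety. So we may take $c=\widetilde c\,[G/B]$. $\square$

## 5. The constant

We compute $c$ on the generically trivial family $\mathcal N_0$. Put $\mathcal Y_\lambda=\mathcal N_0\times_{\mathcal B}\mathcal N_\lambda$. Proposition 4.1 gives

$$c\,\mathbb L^{2u(g-1)}=\lim_{\lambda\to\infty}\mathbb L^{-\langle2\rho,\lambda\rangle}[\mathcal Y_\lambda].\tag{1}$$

Let $\mathcal Y_\lambda^\circ$ be the open substack where the two $B$-reductions are generically opposite.

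**Lemma 5.1.** *In (1) we may replace $\mathcal Y_\lambda$ by $\mathcal Y^\circ_\lambda$.*

*Proof.* Work over $\bar k$, and fix distinct points $x_1,\dots,x_a$ of $C$. Suppose that $\lambda$ has depth greater than $2g-2+a$. For $P_B\in\mathcal N_\lambda$, the root filtration gives $H^1\bigl((\mathfrak g/\mathfrak b)_{P_B}(-\sum x_i)\bigr)=0$.

So for a fixed $G$-bundle $P$, the scheme of $B$-reductions of this degree is smooth of dimension $\langle2\rho,\lambda\rangle+O(1)$, and its evaluation map to $\prod P_{x_i}/B$ is smooth. A reduction that is not generically opposite to a given one fails to be opposite at every $x_i$. This condition has codimension $a$. Identifying the $T$-bundle with $\mathcal T_\lambda$ adds at most $r$ dimensions. Therefore

$$\dim(\mathcal Y_\lambda\setminus\mathcal Y_\lambda^\circ)\le\langle2\rho,\lambda\rangle-a+O(1).$$

Since $a$ is arbitrary, the lemma follows. $\square$

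Let $\mathrm{Div}$ be the monoid of sums $\sum\alpha^\vee D_\alpha$, where $\alpha$ runs over the simple roots and the $D_\alpha$ are effective divisors. Let $\mathrm{Div}^\mu$ be its component of degree $\mu$. Addition of divisors makes $\prod_\mu M(\mathrm{Div}^\mu)$ a commutative ring. For a positive root $\gamma$, put $h_\gamma=\langle\rho,\gamma^\vee\rangle$ and

$$\zeta_\gamma(z)=\sum_{n\ge0}z^n\,[\,C^{(n)}\to\mathrm{Div},\ D\mapsto\gamma^\vee D\,].$$

Write $\lambda=\sum\lambda_\alpha\alpha^\vee$. Let $\mathrm{ev}_\lambda$ denote integration after pullback to the variety of points of $\mathrm{Div}^\lambda$ equipped with isomorphisms $\mathcal O(D_\alpha)\cong\mathcal O(\lambda_\alpha x)$. The next lemma is a Gindikin–Karpelevich formula.

**Lemma 5.2.** $\displaystyle[\mathcal Y_\lambda^\circ]=\mathrm{ev}_\lambda\prod_{\gamma>0}\frac{\zeta_\gamma(\mathbb L^{h_\gamma})}{\zeta_\gamma(\mathbb L^{h_\gamma-1})}.$

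*Proof.* Choose a reduced expression $s_1\cdots s_u$ for the longest element $w_\circ$, with corresponding simple roots $\alpha_j$. Put $\beta_j=s_1\cdots s_{j-1}\alpha_j$ and $\gamma_j=-w_\circ\beta_j$. Each of the sequences $(\beta_j)$ and $(\gamma_j)$ lists the positive roots, and $h_{\gamma_j}=h_{\beta_j}$.

Over any field, two generically opposite reductions are joined by a unique gallery $\sigma_0,\dots,\sigma_u$ of reductions in which $\sigma_{j-1}$ and $\sigma_j$ have generic relative position $s_j$. At step $j$, the representation $V_{\alpha_j}$ and the reduction $\sigma_{j-1}$ give an extension of line bundles

$$0\to\mathcal L_j\to\mathcal E_j\to\mathcal L'_j\to0.$$

The reduction $\sigma_j$ is a line subbundle of $\mathcal E_j$ that maps isomorphically onto $\mathcal L'_j(-D_j)$ for some effective divisor $D_j$. The associated $T$-bundles satisfy $\mathcal T^j=(s_j\mathcal T^{j-1})(-\alpha_j^\vee D_j)$. Hence

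$$s_1\cdots s_j\,\mathcal T^j=\mathcal T^0\Bigl(\sum_{i\le j}\beta_i^\vee D_i\Bigr).\tag{2}$$

Fix the degrees $n_j=\deg D_j$. Let $\mathcal Z_\nu$ be the stack of such galleries with $\sigma_0\in\mathcal N_\nu$.

The class of $\mathcal Z_\nu$ over $\prod C^{(n_j)}$ is independent of $\nu$. This is the locality of Zastava spaces [BFGM], and the proof is as follows. Away from the $D_j$, the reductions $\sigma_0$ and $\sigma_u$ are opposite, so the bundle and its gallery are canonically induced from $\mathcal T_\nu$. By gluing, the fibre over a field-valued point $(D_j)$ depends only on the restriction of $\mathcal T_\nu$ to a neighbourhood of $\bigcup D_j$. We can choose this neighbourhood so that $\mathcal T_\nu$ is trivial on it. Now spread out and use noetherian induction.

By (2), the degree of $\mathcal L_j\otimes\mathcal L_j'^{-1}$ is

$$a_j=-\langle\beta_j,\nu\rangle+\sum_{i<j}n_i\langle\beta_j,\beta_i^\vee\rangle.$$

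Choose $\nu$ so that every $a_j>2g-2$. For an effective divisor $D$, the lifts of $\mathcal L_j'(-D)\hookrightarrow\mathcal L_j'$ to $\mathcal E_j$ then form an affine space of dimension $a_j+\deg D+1-g$. By saturation, a lift is the same as a choice of $\sigma_j$ with $D_j\le D$.

Put $\zeta(z)=\sum z^n[C^{(n)}]$ in the convolution ring of effective divisors on $C$. Relative to all earlier choices, the class of the choices of $\sigma_j$ over $C^{(n_j)}$ is therefore the degree $n_j$ part of

$$\mathbb L^{a_j+1-g}\,\zeta(\mathbb L)/\zeta(1).$$

Since $\sum_{j>i}\beta_j=\rho+s_1\cdots s_i\rho$, we have $\sum_{j>i}\langle\beta_j,\beta_i^\vee\rangle=h_{\beta_i}-1$. It follows that

$$n(\nu)+\sum_j(a_j+1-g)=\sum_jn_j(h_{\gamma_j}-1).$$

So $[\mathcal Z_\nu]$ is the external product of the degree $n_j$ parts of $\zeta(\mathbb L^{h_{\gamma_j}})/\zeta(\mathbb L^{h_{\gamma_j}-1})$. The same holds for $\mathcal Z_0$. For $\nu=0$, equation (2) says that $\mathcal T^u$ is the trivial bundle twisted by $-\sum\gamma_j^\vee D_j$. Summing over the $n_j$ and adding an identification $\mathcal T^u\cong\mathcal T_\lambda$ gives the formula. $\square$

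*Proof of Theorem B.* By Lemma 5.2,

$$\mathbb L^{-\langle2\rho,\lambda\rangle}[\mathcal Y_\lambda^\circ]=\mathrm{ev}_\lambda\Bigl(\Psi\cdot\prod_{\alpha\text{ simple}}\zeta_\alpha(\mathbb L^{-1})\Bigr),\qquad
\Psi=\frac{\prod_{h_\gamma\ge2}\zeta_\gamma(\mathbb L^{-h_\gamma})}{\prod_{\gamma>0}\zeta_\gamma(\mathbb L^{-h_\gamma-1})}.$$

Every argument in $\Psi$ is $\mathbb L^{-j}$ with $j\ge2$. So the component $\Psi_\mu$ has filtration degree tending to $-\infty$ as $\mu$ grows.

Over a point $(D'_\alpha)$ of $\mathrm{Div}^\mu$, the factors for the simple roots contribute

$$\prod_\alpha\mathbb L^{\mu_\alpha-\lambda_\alpha}\bigl[H^0(\mathcal O(\lambda_\alpha x-D'_\alpha))\setminus0\bigr].$$

This always has relative dimension at most $r$. For fixed $\mu$ and large $\lambda$, it equals $\prod_\alpha(\mathbb L^{1-g}-\mathbb L^{\mu_\alpha-\lambda_\alpha})$. The limit in (1) is therefore $\mathbb L^{r(1-g)}\sum_\mu\int\Psi_\mu$.

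Integration sends $\zeta_\gamma(z)$ to $Z(C,z)$. By Kostant's theorem on exponents, for $j\ge2$ the number of positive coroots of height $j-1$, minus the number of height $j$, is the number of $i$ with $d_i=j$. Thus

$$\sum_\mu\int\Psi_\mu=\prod_iZ(C,\mathbb L^{-d_i})^{-1}.$$

Since $\dim G=2u+r$, equation (1) gives $c=\mathsf V^{-1}$. $\square$

## 6. Tight fields

Fix one of the two families of relations: the $G$-torsor relations or the Severi–Brauer relations. Each relation has the form $[Y]-[Y']$, with $Y$ and $Y'$ varieties over some $X$. The relations make sense over any extension of $k$, are stable under base change in $X$, and spread out.

Let $\mathcal A$ be $\mathbb Z[\mathbb L]$ with all monic polynomials inverted. It maps to $\widehat{\mathcal M}$. Put $R(Y)=K_0(\mathrm{Var}_Y)\otimes_{\mathbb Z[\mathbb L]}\mathcal A$, and write $R(K)$ for $R(\operatorname{Spec}K)$. By spreading out, $R$ commutes with unions of fields, and $R(K(Y))=\varinjlim R(U)$ over the dense open subsets $U$ of an integral variety $Y$.

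A *system* over a field $K_0\supset k$ consists of ideals $J_K\subset R(K)$, one for each extension $K/K_0$, with these properties:

- **(S1)** Embeddings $K\to K'$ over $K_0$ send $J_K$ into $J_{K'}$. If $K$ is the union of a chain of fields $K_i$, then $J_K$ is the union of the images of the $J_{K_i}$.
- **(S2)** If $Y$ is a $K$-variety and $\xi\in R(Y)$ satisfies $\xi_y\in J_{\kappa(y)}$ for every $y\in Y$, then $\int_Y\xi\in J_K$.
- **(S3)** $J_K$ contains the chosen relations over $K$.

For example, the $\mathcal A$-spans of the relations form a system. To check (S2), spread out an expression for $\xi$ at a generic point of $Y$ and use noetherian induction.

Call $K$ *live* for $J$ if $J_K\ne R(K)$. Call $K$ **tight** if there is a system for which $K$ is live and every $K$-variety without a $K$-point has class in $J_K$.

**Lemma 6.1.** *Let $J$ be a system over $K$.*

*(a) If $K$ is live, it has a live extension that is tight.*

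*(b) If $\xi\in R(K)$ vanishes in $R(\Omega)$ for every tight extension $\Omega/K$, then $\xi\in J_K$.*

*Proof.* (a) We use the usual construction of existentially closed fields. Well-order the isomorphism classes of $K$-varieties. For each in turn, enlarge the current field to a live field over which the variety has a point, if this is possible. Take unions at limit stages; they are live by (S1). Repeat the whole process countably many times, starting each round from the field just obtained, and let $\Omega$ be the union.

An $\Omega$-variety $X$ is defined at the start of some round. If it has a point over a live extension of $\Omega$, it acquired a point during that round. So if $X(\Omega)=\emptyset$, no residue field of $X$ is live. Applying (S2) to $\xi=1$ gives $[X]\in J_\Omega$.

(b) The ideals $J'_{K'}=\{\eta\in R(K'):\eta\xi\in J_{K'}\}$ also form a system. If $\xi\notin J_K$, then $K$ is live for $J'$. By (a), there is a tight extension $\Omega$ with $\xi\notin J_\Omega$. This contradicts the hypothesis. $\square$

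**Proposition 6.2.** *Suppose $H^1(K(C),G)=1$ for every tight field $K$. Then $[\mathcal B]\equiv\mathsf V$ modulo the closed ideal $\mathcal I\subset\widehat{\mathcal M}$ generated by the chosen relations.*

*Proof.* Put $\phi=m-\mathsf V^{-1}[\mathcal B]$. For a variety $X$ over $\mathcal B$, write $\int_X\phi$ for the integral of the pullback of $\phi$.

Let $S\to\mathcal B$ be a family over an integral variety. For $K\supset k(S)$, let $J_K$ be the $\mathcal A$-span of the relations and of the classes of $K$-varieties on which this family is generically trivial. Generic triviality spreads out, so $J$ is a system. By hypothesis, no tight field is live. Lemma 6.1(a) gives $1\in J_{k(S)}$. On a dense open subset $U\subset S$, we therefore have

$$1=\sum_ia_i[X_i]+\sum_jb_j([Y_j]-[Y_j'])\quad\text{in }R(U).$$

Here $a_i,b_j\in\mathcal A$, the $X_i$ are generically trivial families, and the last terms are relations.

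Apply the $\mathcal A$-linear map $[X]\mapsto\int_X\phi$. The $X_i$ contribute zero by Theorem B. The pullback of $\phi$ to $U$ is a limit of combinations of $U$-varieties, and relations are stable under base change. So the other terms contribute elements of $\mathcal I$. Thus $\int_U\phi\in\mathcal I$.

By noetherian induction and §2, we get $\int_{\mathcal U}\phi\in\mathcal I$ for every finite type open substack $\mathcal U\subset\mathcal B$. In the limit, $1-\mathsf V^{-1}[\mathcal B]\in\mathcal I$. $\square$

Over a tight field one can count much as over a finite field. Let $K$ be tight for $J$, and put $\Lambda=R(K)/J_K$. This is a nonzero $\mathcal A$-algebra, so **no monic polynomial in $\mathbb L$ vanishes in $\Lambda$**. For a finite separable extension $E/K$ and a quasi-projective $E$-variety $X$, put $\#X=[R_{E/K}X]\in\Lambda$.

**Lemma 6.3.** *(a) The function $\#$ is additive and multiplicative. It satisfies $\#\mathbb A^1_E=\mathbb L^{[E:K]}$, and $\#X=0$ if $X(E)=\emptyset$.*

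*(b) Let $1\to H'\to H\to H''\to1$ be an exact sequence of smooth affine $K$-groups. If $H(\Omega)\to H''(\Omega)$ is onto for every tight $\Omega\supset K$, then $\#H=\#H'\cdot\#H''$.*

*Proof.* (a) Only additivity needs an argument. If $Z\subset X$ is closed with complement $U$, then the complement of $R_{E/K}Z\sqcup R_{E/K}U$ in $R_{E/K}X$ has no $K$-point.

(b) For $y\in H''$, the fibre $H_y$ becomes isomorphic to $H'$ over every tight extension of $\kappa(y)$. Apply Lemma 6.1(b) to $[H_y]-[H']$, and then apply (S2). $\square$

## 7. Torsor relations force cohomological dimension one

In this section, "tight" refers to the $G$-torsor relations, and $G$ and $k$ are as in Theorem A. Let $p\in\{2,3\}$ be a torsion prime of $G$. If $3$ is a torsion prime, then so is $2$.

We use two theorems of Merkurjev and Suslin [MS], for fields $E$ of characteristic different from $p$:

- $K_2(E)/p\cong H^2(E,\mu_p^{\otimes2})$.
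- For a central simple $E$-algebra $A$ of degree $p$, an element $c\in E^\times$ is a reduced norm if and only if $[A]\cup(c)=0$.

**Theorem 7.1.** *Every tight field $K$ has $\mathrm{cd}_p(K)\le1$.*

The first lemma is the counting argument.

**Lemma 7.2.** *Let $K$ be tight, $E/K$ finite separable, and $A$ a central simple $E$-algebra of degree $p$. Suppose that $\mathrm{Nrd}:(A\otimes_K\Omega)^\times\to(E\otimes_K\Omega)^\times$ is onto for every tight $\Omega\supset K$. Then $A$ is split.*

*Proof.* Suppose that $A$ is a division algebra, and put $q=\mathbb L^{[E:K]}$. Its only noninvertible element is $0$, so Lemma 6.3 gives

$$q^{p^2}-1=\#\mathrm{GL}_1(A)=(q-1)\,\#\mathrm{SL}_1(A).\tag{3}$$

The Cayley transform $w\mapsto(w+1)(w-1)^{-1}$ is an involution of the open set where $w-1$ is invertible. The only rational point outside this set is $1$. Hence

$$\#\mathrm{SL}_1(A)=1+\#\{w\in A:\mathrm{Nrd}(w+1)=\mathrm{Nrd}(w-1)\}.$$

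If $p=2$, the equation is $\mathrm{Trd}(w)=0$. So $\#\mathrm{SL}_1(A)=q^3+1$, and (3) becomes $q^3-q=0$. This is impossible in $\Lambda$.

If $p=3$, the equation is $\mathrm{Srd}(w)=-1$, where $\mathrm{Srd}$ is the second coefficient of the reduced characteristic polynomial. On $M_3(E)$, this quadratic form is $4\mathbb H\perp\langle-1\rangle$, where $\mathbb H$ is the hyperbolic plane. Since $A$ has a cubic splitting field, Springer's theorem shows that it has the same form on $A$.

For any $\delta\ne0$, separating the cases $(y_1,\dots,y_4)\neq0$ and $(y_1,\dots,y_4)=0$ gives

$$\#\Bigl\{\sum_{i=1}^4y_iy'_i+\delta z^2=-1\Bigr\}=(q^4-1)q^4+q^4\,\#\{\delta z^2=-1\}=q^8\pm q^4.\tag{4}$$

For $\delta=-1$ the sign is $+$. So $\#\mathrm{SL}_1(A)=q^8+q^4+1$, and (3) becomes $q^8-q^5+q^4-q=0$. This too is impossible. $\square$

**Lemma 7.3.** *Over a tight field, every central simple algebra of degree $p$ is split.*

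*Proof.* Let $\Omega$ be tight. A $G$-torsor $Y$ over $\Omega$ has $\#Y=\#G$, which is a monic polynomial in $\mathbb L$. So $Y$ has a point, and $H^1(\Omega,G)=1$.

Some simple factor of $G$ contains $G_2$ (if $p=2$) or $F_4$ (if $p=3$) with Dynkin index one, through the standard inclusions $G_2\subset\mathrm{Spin}_7\subset\mathrm{Spin}_n$ and $G_2\subset F_4\subset E_6\subset E_7$. Hence the Rost invariant vanishes on all torsors over $\Omega$ under this subgroup.

Let $A$ have degree $p$ over $\Omega$, and let $c\in\Omega^\times$. The Cayley–Dickson algebra of $(A,c)$ for $p=2$, or its first Tits construction for $p=3$, has Rost invariant $\pm[A]\cup(c)$ [KMRT, §§31, 33, 40]. So $c$ is a reduced norm. This holds over every tight field, so Lemma 7.2 applies with $E=K$. $\square$

**Lemma 7.4.** *If $K$ is tight, then $K_2(K(\mu_p))/p=0$.*

*Proof.* If $\mu_p\subset K$, this follows from Lemma 7.3. Otherwise $p=3$ and $K'=K(\mu_3)$ is quadratic over $K$. Write $z\mapsto\bar z$ for its conjugation, and let $\omega$ be a primitive cube root of unity.

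The group $K_2(K')$ is generated by symbols $\{b,z\}$ with $b\in K^\times$ [BT]. Since $z^2=(z\bar z)(z/\bar z)$, it suffices to split the symbol algebra

$$A=(b,z):\qquad i^3=b,\quad j^3=z,\quad ij=\omega ji,$$

in the two cases $z\bar z=1$ and $z\in K^\times$.

*Case 1: $z\bar z=1$.* The semilinear automorphism $i\mapsto i$, $j\mapsto j^{-1}$ descends $A$ to $K$. So $A$ is split by Lemma 7.3.

*Case 2: $z\in K^\times$.* There is a unitary involution $\tau$ on $A$ fixing $i$ and $j$. Consider the sequence of $K$-groups

$$1\to\mathrm{SU}(A,\tau)\to\mathrm U(A,\tau)\xrightarrow{\ \mathrm{Nrd}\ }\mathrm U(1)\to1.$$

We claim that the last map is onto on $\Omega$-points for every tight $\Omega\supset K$. If $\mu_3\subset\Omega$, this follows from Lemma 7.3. Otherwise let $e\in\Omega(\mu_3)$ satisfy $e\bar e=1$. By Case 1 over $\Omega$, the algebra $(b,e)$ is split. So $e$ is the norm of an element $y$ of the commutative $\tau$-stable subalgebra $\Omega(\mu_3)[i]$. The unitary elements $y/\tau(y)$ and $e$ have reduced norms $e^2$ and $e^3$. This proves the claim.

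Suppose $A$ is a division algebra. Apart from $1$ and pieces without rational points, the Cayley transform identifies $\mathrm U(A,\tau)$ with the nine-dimensional space of skew elements. Thus $\#\mathrm U(A,\tau)=\mathbb L^9+1$. Similarly $\#\mathrm U(1)=\mathbb L+1$.

The subgroup $\mathrm{SU}(A,\tau)$ corresponds to the skew elements with $\mathrm{Srd}(w)=-1$. On skew elements, $\mathrm{Srd}$ is a nondegenerate quadratic form over $K$. By Lemma 7.3 for the prime $2$, ternary forms over $K$ are isotropic. So this form is $4\mathbb H\perp\langle\delta\rangle$ for some $\delta$. By (4) and Lemma 6.3(b),

$$\mathbb L^9+1=(\mathbb L+1)(\mathbb L^8\pm\mathbb L^4+1).$$

The right side minus the left side is monic of degree $8$, a contradiction. $\square$

*Proof of Theorem 7.1.* We prove the following by induction on $n$, for all tight fields at once:

> If $K$ is tight and $[E:K(\mu_p)]\le n$, then $K_2(E)/p=0$.

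The case $n=1$ is Lemma 7.4. Let $n\ge2$. Purely inseparable extensions do not change Galois cohomology, so we need only treat separable extensions.

Let $\Omega$ be tight and $\Omega'=\Omega(\mu_p)$. We first show that the Milnor group $K_3(E')/p$ vanishes for every separable extension $E'/\Omega'$ of degree at most $n$. In degree less than $n$, this follows from $K_2(E')/p=0$.

In degree $n$, write $E'=\Omega'[t]/(f)$. Represent the entries of a symbol by polynomials $a,b,c$ of degree less than $n$. Milnor's split exact sequence [Mi] gives

$$0\to K_3(\Omega')/p\to K_3(\Omega'(t))/p\to\bigoplus_\pi K_2(\Omega'[t]/\pi)/p\to0,$$

where $\pi$ runs over the monic irreducible polynomials. The symbol $\{a,b,c\}$ can have residues only at those $\pi$ of degree less than $n$. These residue groups vanish by induction, and so does the left-hand group. Thus $\{a,b,c\}=0$ in $K_3(\Omega'(t))/p$. Specializing at $f$ shows that $K_3(E')/p=0$.

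Now let $K$ be tight, $E/K(\mu_p)$ separable of degree $n$, and $A$ a symbol algebra of degree $p$ over $E$. For tight $\Omega\supset K$, the algebra $E\otimes_K\Omega$ is a product of fields $E'$ as above. Over each of them all classes $[A]\cup(c)$ vanish, so the reduced norm is onto. Lemma 7.2 shows that $A$ is split. Hence $K_2(E)/p=0$, which completes the induction.

It follows that $H^2(-,\mathbb Z/p)$ vanishes on a Sylow $p$-subgroup of the absolute Galois group of $K$. So $\mathrm{cd}_p(K)\le1$. $\square$

We need the following known cases of Serre's Conjecture II.

**Fact 7.5.** *Suppose $G$ has no factor $E_8$. Let $F$ be a field with $\operatorname{char}F\ne p$ and $\mathrm{cd}_p(F)\le2$ for each torsion prime $p$ of $G$. Then $H^1(F,G)=1$.*

Indeed, $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$ have no nontrivial torsors over a field. For $\mathrm{Spin}_n$, we have $I^3F=0$ in the Witt ring. So by Merkurjev's theorem, forms are classified by rank, discriminant and Clifford invariant. The spinor norm of a split form is onto, so all torsors are trivial. For split $G_2$, $F_4$, $E_6$ and $E_7$, the Rost invariant has trivial kernel [KMRT, Ga], and its order involves only the torsion primes.

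*Proof of Theorem A.* Let $K$ be tight. By Theorem 7.1 and [Se1, II.4.2], we have $\mathrm{cd}_p(K(C))\le2$ for each torsion prime $p$. Fact 7.5 gives $H^1(K(C),G)=1$. Apply Proposition 6.2. $\square$

Behrend and Dhillon also asked how $\widehat{\mathcal M}^G$ compares with $\widehat{\mathcal M}$ for various $G$. Outside type $E_8$, at most three rings occur.

**Corollary 7.6.** *For groups satisfying the hypotheses of Theorem A, the quotient $\widehat{\mathcal M}^G$ depends only on the set of torsion primes of $G$.*

*Proof.* Let $G'$ be another such group with the same torsion primes. By Theorem 7.1 and Fact 7.5, $G'$-torsors are trivial over fields that are tight for $G$. By Lemma 6.1(b) and (S2), the $G'$-torsor relations lie in the $\mathcal A$-span of the $G$-torsor relations. Now exchange $G$ and $G'$. $\square$

## 8. Type $E_8$

In this section $\operatorname{char}k=0$, and "tight" refers to the Severi–Brauer relations. A finite group is *hyperelementary* if it has the form $\Gamma_0\rtimes\Gamma_1$, where $\Gamma_1$ is an $l$-group for some prime $l$ and $\Gamma_0$ is cyclic of order prime to $l$.

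**Lemma 8.1.** *A tight field $K$ has $\mathrm{cd}(K)\le1$, and the Galois group $\Gamma$ of each finite Galois extension of $K$ is hyperelementary.*

*Proof.* A Severi–Brauer variety $Y$ over a finite extension of $K$ has $\#Y=\#\mathbb P^n\neq0$, so it has a point. Thus all finite extensions of $K$ have trivial Brauer group, and $\mathrm{cd}(K)\le1$.

In particular, torsors under tori are trivial over all tight fields. By Lemma 6.3(b), $\#$ is multiplicative on exact sequences of tori. The torus with character lattice $\mathbb Z[\Gamma/H]$ has count $\mathbb L^{[\Gamma:H]}-1$, which is a unit. Every $\Gamma$-lattice is a quotient of a free one, so every torus split by $\Gamma$ has unit count. We obtain a homomorphism $G_0(\mathbb Z\Gamma)\to\Lambda^\times$, where $G_0$ is the Grothendieck group of lattices for exact sequences.

Suppose $\Gamma$ is not hyperelementary. Solomon's induction theorem [So] expresses the trivial character as an integral combination of permutation characters induced from hyperelementary subgroups. These subgroups are proper. So there is an element

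$$\theta=[\mathbb Z]-\sum_{H\ne\Gamma}n_H[\mathbb Z[\Gamma/H]]$$

in the kernel of $G_0(\mathbb Z\Gamma)\to G_0(\mathbb Q\Gamma)$.

This kernel has square zero [Sw]. Indeed, it is generated by classes of $\mathbb F_l\Gamma$-modules, and its elements have zero image in each $G_0(\mathbb F_l\Gamma)$ by the Brauer–Nesbitt theorem. Expanding $\theta^2=0$ expresses $[\mathbb Z]$ as a combination of classes $[\mathbb Z[\Gamma/H]]$ with $H\ne\Gamma$. Hence, in $\Lambda$,

$$(\mathbb L-1)\prod_i(\mathbb L^{a_i}-1)=\prod_j(\mathbb L^{b_j}-1),$$

where $a_i,b_j\ge2$ and, by comparing ranks, $1+\sum a_i=\sum b_j$. The right side minus the left side is monic of degree $\sum a_i$, a contradiction. $\square$

We use two results on the split group $E_8$ over a field $F$ of characteristic zero.

- If $\mathrm{cd}_p(F)\le1$ for $p=2,3,5$, then $H^1(F,E_8)=1$ [Se2, §4].
- If $\mathrm{cd}(F)\le2$, then an $E_8$-torsor split by a cyclic extension of degree $2$, $3$ or $5$ is trivial [Gi, Théorème 11].

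*Proof of Theorem C.* Let $K$ be tight. Then $\mathrm{cd}(K(C))\le2$. By Fact 7.5 and Proposition 6.2, it suffices to show that $H^1(K(C),E_8)=1$.

A hyperelementary group $\Gamma_0\rtimes\Gamma_1$ has a normal subgroup of order prime to $30$ whose quotient is a solvable $\{2,3,5\}$-group. If $l\le5$, take the part of $\Gamma_0$ of order prime to $30$. If $l\ge7$, then $\Gamma_1$ centralizes the $\{2,3,5\}$-part of $\Gamma_0$, and we take the subgroup generated by $\Gamma_1$ and the remaining part.

These normal Hall subgroups are unique and compatible with quotients. By Lemma 8.1, there is therefore a prosolvable $\{2,3,5\}$-extension $K_\infty/K$ such that the absolute Galois group of $K_\infty$ has order prime to $30$.

It follows that $\mathrm{cd}_p(K_\infty(C))\le1$ for $p=2,3,5$. So every $E_8$-torsor over $K(C)$ splits over $K_\infty(C)$. It then splits over a finite tower of cyclic extensions of degrees $2$, $3$ and $5$. Applying Gille's theorem down the tower shows that it is trivial. This proves the first assertion.

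It remains to check the Severi–Brauer relations in motives. Let $\pi:R_{X'/X}Y\to X$ be the projection, with $X$ connected. Over a Galois cover of $X$ that splits $X'$, this is a fibre product of Severi–Brauer schemes $Y_i$. The monomials $\prod c_1(\omega_{Y_i})^{e_i}$ in the relative canonical classes, with $0\le e_i\le n$, give a Galois-equivariant map

$$\bigoplus_{e}\mathbb Q(-|e|)[-2|e|]\longrightarrow\pi_*\mathbb Q$$

of rational motives over the cover [CD]. It is an isomorphism, as one checks étale locally by the projective bundle theorem. Taking invariants shows that $\pi_*\mathbb Q$ does not depend on $Y$. So the two varieties in each relation have the same motive with compact support. By [Bo], they have the same class in the Grothendieck ring of Chow motives. $\square$

**Remark.** The first obstacle to extending Theorem A to $E_8$ is Lemma 7.2 for $p=5$. In that case the Cayley transform turns $\mathrm{SL}_1(A)$ into a quartic hypersurface, whose class I have not been able to compute.
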